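\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,yhmath,hyperref}

\theoremstyle{remark}
\newtheorem{para}{\bf}[section]
\newtheorem{assumption}[para]{\bf Assumption}
\theoremstyle{plain}
\newtheorem{thm}[para]{\bf Theorem}
\newtheorem{lemma}[para]{\bf Lemma}
\newtheorem{cor}[para]{\bf Corollary}
\newtheorem{prop}[para]{\bf Proposition}

\newcommand{\bG}{{\bf G}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Dcap}{\wideparen{\mathcal D}}
\newcommand{\fra}{{\mathfrak a}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\frl}{{\mathfrak l}}
\newcommand{\frmm}{{\mathfrak m}}
\newcommand{\frt}{{\mathfrak t}}
\newcommand{\frx}{{\mathfrak x}}
\newcommand{\fry}{{\mathfrak y}}
\newcommand{\frz}{{\mathfrak z}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Ann}{{\rm Ann}}
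\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\sub}{\subset}
\newcommand{\vep}{\varepsilon}
\begin{document}

\title[Strong admissibility and coherence]{Strong admissibility and the coherence of differential operators of infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a reductive group over a finite extension of $\Qp$ we prove that every admissible locally analytic representation of finite length is strongly admissible. The proof rests on a description of closed two-sided ideals in distribution algebras, which is obtained by transferring the Orlik--Strauch comparison of twisted modules from category $\cO$ to bimodules. We also decide the coherence problem for differential operators of infinite order. The sheaf $\Dcap$ on a smooth rigid analytic space is coherent, and its coadmissible modules are exactly the coherent ones. Sato's sheaf $\cD^\infty$ on a complex manifold of positive dimension is never coherent.
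\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix a finite extension $L/\Qp$, a connected reductive $L$-group $\bG$, and a compact open subgroup $H$ of $G = \bG(L)$. Schneider and Teitelbaum defined two finiteness conditions for a locally analytic $G$-representation $V$ on a space of compact type. It is {\it strongly admissible} \cite{ST1} if its dual is finitely generated over the distribution algebra $D(H)$, that is, if there is a closed $H$-equivariant embedding
$$V \hookrightarrow C^{an}(H,K)^t$$
for some $t$. It is {\it admissible} \cite{ST3} if its dual is coadmissible. The second condition is weaker, and it is the one which yields an abelian category.

For smooth representations the first condition bounds the multiplicities of the $H$-types, and a theorem of Harish-Chandra implies that it holds for all smooth representations of finite length \cite[2.2]{ST2}. It is also known for their tensor products with algebraic representations \cite[3.3]{ST2}, for the representations ${\mathcal F}^G_P(M,\pi)$ of Orlik and Strauch with $\pi$ of finite length \cite[3.11]{OS}, and for closed subrepresentations of the locally analytic vectors of an admissible Banach representation \cite{ST3}, \cite[6.2]{Em}. None of this covers a general irreducible admissible representation. Our first result does, without restrictions on $\bG$, $L$ or $p$.

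\begin{thm}\label{main} Every admissible locally analytic representation of $G$ which is topologically of finite length is strongly admissible.
\end{thm}

The same finiteness problem arises for differential operators of infinite order, where it asks whether these form a coherent sheaf of rings. On a complex manifold, Sato's sheaf $\cD^\infty$ is faithfully flat over the coherent sheaf $\cD$, cf. \cite{SKK}, \cite{Bj}, \cite{MN}. Whether $\cD^\infty$ is itself coherent is an old question which, to our knowledge, has not been answered in any positive dimension. On rigid analytic spaces Ardakov and Wadsley constructed the analogous sheaf $\Dcap$, as the completed enveloping algebra of the tangent algebroid. They work with coadmissible modules on the ground that such completed enveloping algebras are not coherent \cite[1.3]{AW3}. We show that the tangent algebroid is an exception.

\begin{thm}\label{main2} (i) Let $X$ be a smooth rigid analytic space over a complete discretely valued field of characteristic zero. Then $\Dcap_X$ is a coherent sheaf of rings, and a $\Dcap_X$-module is coadmissible if and only if it is coherent.

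(ii) Let $X$ be a complex manifold of positive dimension. Then $\cD^\infty_X$ is not coherent. Each of its stalks has a left ideal with three generators which is not finitely presented.
\end{thm}

The analogue of (i) holds for the reduction of $D(H)$ at a generic infinitesimal character, cf. \ref{coherentD}.

Theorem \ref{main} and Theorem \ref{main2} (i) both come from a criterion, \ref{criterion}, by which a shortage of two-sided ideals forces coadmissible modules to be finitely generated. Its proof combines Stafford's device for generating modules over simple rings \cite{Sta} with a Baire argument of the kind used on Stein spaces by Forster \cite{Fo}. For $\Dcap$ the two-sided ideals are easily found. For $D(H)$ this is the main work. We show in \ref{control} that, once an infinitesimal character is fixed, the closed two-sided ideals come from $U(\frg)$, up to an error caused by finite-dimensional modules of the simple factors of $\frg$. In particular, Duflo's classification of primitive ideals extends to $D(H)$, cf. \ref{primes}. The closest earlier results concern affinoid enveloping algebras, for which Stanciu \cite{Stn} proved a theorem of Duflo type in answer to a question of \cite{AW2}. The Banach completions of $D(H)$ are crossed products of these algebras with finite groups of unbounded order, and it is the finite groups that we have to deal with.

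For this we use the central idea of the irreducibility proof of Orlik and Strauch \cite[4.5, 4.7]{OS}, \cite{OS2}. Over a completed enveloping algebra their modules split into twists of one completed highest weight module. Distinct twists are not isomorphic, since an isomorphism would make the exponential series of a large root vector converge. We replace the pair $(\frg,{\mathfrak p})$ by $\frg \times \frg$ with its diagonal, and the highest weight module by the completed enveloping algebra itself. A common subquotient of two twists is then acted on boundedly by two different diagonals, and again the powers of a root vector forbid this. The example for \ref{main2} (ii) resembles this comparison. A module and a twist of it are placed in one infinite product, and the growth of the components is estimated.

We make no assertion about the coherence of $D(H)$ itself, nor about finite presentation in \ref{main}. The estimates in $U(\frg)$ that we need are postponed to section \ref{estimates}, whose proofs use none of the preceding results.

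{\it Notation and conventions.} The coefficient field $K$ is a finite extension of $L$, with ring of integers $O_K$, uniformizer $\varpi$, and $|p| = p^{-1}$. Lie algebras are taken over $L$, whereas enveloping algebras and distribution algebras have coefficients in $K$. Modules are left modules, and the dual $V'$ of a representation carries the contragredient action. A family of operators on a Banach space is {\it bounded} if the operator norms are bounded; this depends only on the topology.

\section{Finitely generated coadmissible modules}

In this section $K$ may be any complete discretely valued field of characteristic zero.

\begin{para}\label{FS} Let $A = \varprojlim_n A_n$ be a Fr\'echet--Stein algebra. We use the following facts from \cite[sec. 2, 3]{ST3}. A finitely generated $A_n$-module has a unique Banach module topology, for which submodules are closed and module maps are continuous and strict. If $M$ is coadmissible, then $M_n = A_n \otimes_A M$ is finitely generated, $M = \varprojlim M_n$ is a Fr\'echet space, and $M \to M_n$ has dense image. The functor $M \mapsto M_n$ is exact. Finitely generated submodules of $M$ are closed. Closed submodules, the quotients by them, and finitely presented modules are coadmissible.
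\end{para}

\begin{assumption}\label{hypA} There is an integer $d$, and for each $n$ a bounded $\varpi$-adically complete $O_K$-subalgebra $R_n \sub A_n$, such that $A_n$ is a finitely generated left $R_n[1/\varpi]$-module and $\bar{R}_n = R_n/\varpi R_n$ is a finitely generated commutative algebra of Krull dimension at most $d$ over the residue field.
\end{assumption}

\begin{para} {\it Multiplicities.} The ring $R_n$ is noetherian. Let $N$ be a finitely generated $A_n$-module. A {\it lattice} is a finitely generated $R_n$-submodule $N^\circ$ which spans $N$ over $K$; it is open and bounded. Put $\bar{N} = N^\circ/\varpi N^\circ$, and let $\dim N$ be the dimension of the support of $\bar{N}$. By Nakayama's lemma this is negative only for $N=0$. For $j \ge \max(0,\dim N)$ put
$$e_j(N) = \sum_{\dim \bar{R}_n/{\mathfrak p} = j} {\rm length}\, \bar{N}_{\mathfrak p} \;.$$
These numbers do not depend on $N^\circ$. Indeed, it suffices to compare lattices with $\varpi N^\circ_1 \sub N^\circ_2 \sub N^\circ_1$, and then both reductions are extensions of the modules $N^\circ_1/N^\circ_2$ and $N^\circ_2/\varpi N^\circ_1$, in opposite orders. Using induced lattices one sees that $e_j$ is additive in short exact sequences. We have $e_j(N)=0$ if and only if $\dim N<j$.
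\end{para}

\begin{lemma}\label{semicont} Let $x \in N$. Then $e_j(N/A_nx') \le e_j(N/A_nx)$ for all $x'$ near $x$.
\end{lemma}

\begin{proof} Let $a_1x, \ldots, a_tx$, with $a_i \in A_n$, generate the $R_n$-module $S = A_nx \cap N^\circ$. Suppose that $a_i(x'-x) \in \varpi N^\circ$ for all $i$, and put $S' = A_nx' \cap N^\circ$. Then $a_ix' \in S'$, so that $S \sub S' + \varpi N^\circ$. Hence the reduction $N^\circ/(S'+\varpi N^\circ)$ of $N/A_nx'$ is a quotient of the reduction $N^\circ/(S+\varpi N^\circ)$ of $N/A_nx$.
\end{proof}

\begin{thm}\label{criterion} Suppose \ref{hypA} holds. Let $M$ be a coadmissible $A$-module, and let $n_0$ have the following property: if $J \supset \Ann_A(M)$ is a closed two-sided ideal with $A_{n_0}J = A_{n_0}$, then $JM$ is dense in $M$. If $M_{n_0}$ has $t$ generators, then $M$ is generated by $t+d+1$ elements.
\end{thm}

\begin{proof} {\it Step 1: annihilators of elements.} The generating tuples form an open subset of $M_{n_0}^t$, so one of them comes from $M$. We divide $M$ by the submodule which it generates. The hypothesis passes to coadmissible quotients, so it remains to show that $d+1$ generators suffice when $M_{n_0}=0$.

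Let $\frl$ be the annihilator of an element $x \in M$. As $A/\frl$ embeds into $M$, we have $A_{n_0}\frl = A_{n_0}$. The hypothesis therefore applies to the closure of $\frl A$, and it shows that $\frl M$ is dense in $M$.

{\it Step 2: lowering the dimension at one level.} Let $j \ge 0$ be such that $\dim M_n \le j$ for all $n$. Put $f_n(x) = e_j(M_n/A_nx)$ for $x \in M$. By \ref{semicont} the zero set $\Omega_n \sub M$ of $f_n$ is open. We claim that it is dense.

Given a non-empty open subset of $M$, choose $x$ in it with $f_n(x)$ minimal, and let $\frl$ be the annihilator of $x$. Take $a \in \frl$ and $y \in M$. Put $N = M_n/A_nay$, and let $S$ be the submodule of $M_n/A_nx$ generated by $ay$. For $\tau \in K^*$ we have $ay = \tau^{-1}a(x+\tau y) \in A(x+\tau y)$. For small $\tau$, the choice of $x$ and \ref{semicont}, applied to $N$, give
$$f_n(x) \le f_n(x+\tau y) = e_j\big(N/A_n(x+\tau y)\big) \le e_j(N/A_nx) = f_n(x) - e_j(S) \;.$$
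Hence $e_j(S)=0$. By Step 1 the submodules $S$ obtained in this way have dense sum, so $M_n/A_nx$ is the sum of finitely many of them. Thus $f_n(x)=0$, as claimed.

{\it Step 3: all levels at once.} By Baire's theorem there is an $x \in \bigcap_n \Omega_n$. Then $\dim (M/Ax)_n \le j-1$ for all $n$. Starting from $j=d$, we arrive at the zero module after $d+1$ such steps.
\end{proof}

\begin{para}\label{Dcap} {\it Differential operators on rigid spaces.} Let $Y$ be a connected smooth affinoid with functions $x_1, \ldots, x_r$ whose differentials form a basis of $\Omega^1_Y$. Let $\partial_1, \ldots, \partial_r$ be the dual derivations. Then
$$A = \Dcap(Y) = \Big\{\sum_\alpha a_\alpha \partial^\alpha \;\Big|\; a_\alpha \in \cO(Y), \; \|a_\alpha\|\rho^{|\alpha|} \to 0 \mbox{ for all } \rho>0 \Big\} \;.$$
Choose an affine formal model ${\mathcal A} \sub \cO(Y)$. For large $n$ let $R_n$ be the $\varpi$-adic completion of the ring generated by ${\mathcal A}$ and the $\varpi^n\partial_i$. The algebras $A_n = R_n[1/\varpi]$ define a Fr\'echet--Stein structure on $A$, cf. \cite[sec. 6]{AW3}. Since $\bar{R}_n$ is a polynomial ring in $r$ variables over ${\mathcal A}/\varpi{\mathcal A}$, assumption \ref{hypA} holds with $d=2r$.
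\end{para}

\begin{thm}\label{Dcapfp} For $Y$ as in \ref{Dcap}, every coadmissible $\Dcap(Y)$-module is finitely presented.
\end{thm}

\begin{proof} Let $J \neq 0$ be a closed two-sided ideal of $A$. Identify $A$ with the Fr\'echet space of rigid analytic functions on $Y \times {\mathbb A}^r$ by $\sum a_\alpha\partial^\alpha \mapsto \sum a_\alpha \xi^\alpha$. Left multiplication by $a \in \cO(Y)$ and right multiplication by $\partial_i$ become multiplication by $a$ and by $\xi_i$. Thus $J$ is a closed ideal of $\cO(Y \times {\mathbb A}^r)$. Taking commutators with $\partial_i$ and $x_i$ shows that it is stable under $\partial/\partial x_i$ and $\partial/\partial \xi_i$.

A non-zero function on the connected smooth space $Y \times {\mathbb A}^r$ vanishes to finite order at any given point. In characteristic zero one of its iterated derivatives is then non-zero there. So $J$ has no common zero, and it generates the unit ideal on the product of $Y$ with any closed polydisc. Hence $J$ is dense, and $J=A$.

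By \ref{criterion} every coadmissible module is finitely generated. This applies also to the kernel of a surjection from a finite free module onto it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} (i)] Every admissible open subset of $X$ has an admissible covering by affinoids $Y$ as in \ref{Dcap}. By \cite[Thms. B, C]{AW3}, the functor ${\rm Loc}$ is an exact full embedding of the coadmissible $\Dcap(Y)$-modules into the $\Dcap_Y$-modules, and the coadmissible sheaves are those which are locally in its image. By \ref{Dcapfp} they are therefore exactly the sheaves which are locally of finite presentation. The kernel of a map $\Dcap_Y^{\,t} \to \Dcap_Y$ is coadmissible, hence of finite type. So $\Dcap_X$ is coherent, and over a coherent sheaf of rings the locally finitely presented modules are the coherent ones.
\end{proof}

\section{Locally analytic representations}

\begin{para}\label{setup} {\it The distribution algebra.} Put $\frg = {\rm Lie}(\bG)$, $U = U(\frg)$ and $D = D(H)$, and let $Z$ be the center of $U$. Choose a sufficiently small $H$-stable $O_L$-lattice $\Lambda \sub \frg$ with $[\Lambda,\Lambda] \sub p^2\Lambda$. The groups $H_n = \exp(p^{n+2}\Lambda)$, $n \ge 0$, are then open and normal in $H$. Using the ordered monomials $\frx^\alpha$ in a basis of $\Lambda$, put
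$$\Big\|\sum c_\alpha \frx^\alpha\Big\|_n = \max_\alpha |c_\alpha|p^{n|\alpha|} \;.$$
The unit ball of this norm is the $O_K$-algebra generated by $p^n\Lambda$. The completion $U_n$ of $U$ is a noetherian Banach algebra, flat over $U$, and $\ad(\frx)$ has norm at most $p^{-2}$ on it for $\frx \in \Lambda$. By \cite[sec. 6.2, Thm. 6.5.1]{Ar} there is a Fr\'echet--Stein presentation
\begin{equation}\label{crossed}
D = \varprojlim_n D_n \;, \qquad D_n = \bigoplus_{h \in H/H_n} U_n\delta_h \;,
\end{equation}
in which $\delta_hu = \Ad(h)(u)\delta_h$, and $\delta_{\exp(\frx)} = \sum_j \frx^j/j! \in U_n$ for $\frx \in p^{n+2}\Lambda$. Assumption \ref{hypA} holds with $d = \dim \frg$ and with $R_n$ the unit ball of $U_n$.

For a closed two-sided ideal $J \sub D$, the closure of its image in $D_n$ is the two-sided ideal $J_n = D_nJ$, and $J = \varprojlim J_n$. A two-sided ideal $I \sub U$ is stable under $\Ad(G)$, because $\bG$ is connected. Its closure in $U_n$ is $U_nI = IU_n$. Hence $D_nI = ID_n$, and $DI = \varprojlim D_nI$ is a closed two-sided ideal.
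\end{para}

\begin{assumption}\label{hyp} The group $\bG$ is semisimple and splits over $K$, and $H$ meets the center of $G$ trivially. We write $\frg = \frg_1 \oplus \ldots \oplus \frg_s$ with simple ideals $\frg_i$, and we take $\Lambda = \bigoplus \Lambda_i$ with $\Lambda_i \sub \frg_i$.
\end{assumption}

\begin{para}\label{a} {\it The ideal $\fra$.} Suppose \ref{hyp} holds, and fix an ideal $\frmm \sub Z$ of finite codimension. Only finitely many finite-dimensional simple $U(\frg_i)$-modules are killed by $\frmm \cap U(\frg_i)$. Let $\fra_i \sub U(\frg_i)$ be the annihilator of their direct sum. The algebra $U(\frg_i)/\fra_i^2$ is finite-dimensional, hence semisimple by Weyl's theorem, and so $\fra_i^2 = \fra_i$. Therefore the two-sided ideal
$$\fra = \fra_1 \otimes \ldots \otimes \fra_s \sub U$$
satisfies $\fra^2 = \fra$.
\end{para}

\begin{thm}\label{fg} Suppose \ref{hyp} holds. A coadmissible $D$-module $M$ with $\frmm M=0$ is finitely generated if and only if $M/\overline{\fra M}$ is finitely generated.
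\end{thm}

\begin{proof} One direction is clear. For the other, divide $M$ by the submodule generated by lifts of finitely many generators of $M/\overline{\fra M}$. We may thus assume that $\fra M$ is dense. By Corollary \ref{level} below there is an $n_0$ such that each closed two-sided ideal $J \supset \frmm$ with $J_{n_0} = D_{n_0}$ contains $\fra$. Now apply \ref{criterion}.
\end{proof}

\begin{cor}\label{coherentD} Suppose \ref{hyp} holds, and that for no $i$ does $\frmm \cap U(\frg_i)$ kill a non-zero finite-dimensional $U(\frg_i)$-module. Then every coadmissible $D/\frmm D$-module is finitely presented, and $D/\frmm D$ is a coherent ring.
\end{cor}

\begin{proof} Here $\fra = U$. Apply \ref{fg} to the module and to its module of relations, and note that finitely generated left ideals are coadmissible.
\end{proof}

\begin{cor}\label{nofinite} Suppose \ref{hyp} holds. Let $V$ be an admissible $H$-representation which is killed by an ideal of finite codimension in $Z$. If, for every $i$, it has no non-zero $U(\frg_i)$-finite vector, then it is strongly admissible.
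\end{cor}

\begin{proof} Choose $\frmm$ killing $M=V'$. A vector orthogonal to $\fra_iM$ is $U(\frg_i)$-finite. By the Hahn--Banach theorem each $\fra_iM$ is dense in $M$, and hence so is $\fra M = \fra_1 \cdots \fra_sM$.
\end{proof}

We now drop \ref{hyp}. The next lemma is the substance of Schur's lemma as proved by Dospinescu and Schraen \cite{DS}, and we recall the argument.

\begin{lemma}\label{Schur} Let a finitely generated commutative $K$-algebra act by continuous $H$-endomorphisms on an admissible $H$-representation $V \neq 0$. Then some ideal of finite codimension kills a non-zero vector.
\end{lemma}

\begin{proof} By induction on the number of generators it suffices to find, for one endomorphism $\phi$, a polynomial $f \neq 0$ such that $f(\phi)$ is not injective. Put $M=V'$ and choose $n \ge 1$ with $M_n \neq 0$. After scaling, the transpose $\phi'$ preserves a lattice in $M_n$. This makes $M_n$ a finitely generated module over $U_n\langle T \rangle$, an affinoid enveloping algebra of $\frg \oplus L$. Endomorphisms of simple modules over such an algebra are algebraic over $K$, by the affinoid Quillen lemma \cite[Thm. D and sec. 8]{AW1}. So some $f(T) \neq 0$ kills a simple quotient of $M_n$. Then $f(\phi')M$ is a proper closed submodule of $M$, and $f(\phi)$ has a kernel.
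\end{proof}

\begin{para}\label{factor} We shall also use a standard remark. Let $V$ be an admissible representation of a product $H' \times H''$, on which $D(H'')$ acts through a finite-dimensional quotient $F$. Then $V$ is admissible for $H'$. Indeed, $V'$ is coadmissible over the quotient $D(H') \otimes_K F$ of $D(H' \times H'')$, and this is a finite free $D(H')$-module, cf. \cite[3.7, 3.8]{ST3}.
\end{para}

\begin{proof}[Proof of Theorem \ref{main}] {\it Step 1: reduction to a product.} Finite generation of $V'$ is stable under extensions of modules. It can be tested on any compact open subgroup, and after any finite extension $K'/K$. The representation $V \otimes_K K'$ again has finite length, since over $K$ it is a finite sum of copies of $V$. We may thus enlarge $K$, and we assume that it splits $\bG$.

Let ${\bf C}$ be the connected center of $\bG$, and let $\bG_1, \ldots, \bG_s$ be the almost $L$-simple factors of the simply connected cover of the derived group. The image $G^+$ of $C \times G_1 \times \ldots \times G_s$ in $G$ is open and normal. The quotient $G/G^+$ is finite and abelian, as it embeds into the Galois cohomology group $H^1$ of the kernel of a central isogeny. For large $K$ the representation ${\rm Ind}^G_{G^+}(V)$ is a finite sum of twists of $V$ by characters. It follows that $V$ has finite length over $G^+$. We may therefore assume that $G = C \times G_1 \times \ldots \times G_s$ and that $V$ is topologically irreducible.

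{\it Step 2: the centers.} Let $C_0 \cong {\mathbb Z}_p^e$ be an open subgroup of $C$. Apply \ref{Schur} to the algebra generated by $Z$ and by $e$ topological generators of $C_0$. These operators commute with $G$, so by irreducibility an ideal of finite codimension kills all of $V$. Hence $Z$ and $D(C_0)$ act through finite-dimensional algebras. By \ref{factor}, $V$ is admissible for $G_1 \times \ldots \times G_s$.

{\it Step 3: the factors with finite vectors.} Let $G_f$ be the product of those $G_i$ for which $V$ has a non-zero $U(\frg_i)$-finite vector, and let $G_\infty$ be the product of the others. The vectors killed by a two-sided ideal of $U(\frg_i)$ form a closed $G$-stable subspace. Hence $U(\frg_f)$ acts on $V$ through a finite-dimensional algebra, and for the same reason $V$ is isotypic under it. Thus
$$V = E \otimes_K W \;, \qquad W = \Hom_{\frg_f}(E,V) \;,$$
where $E$ is an irreducible algebraic representation of $G_f$, and $G_f$ acts smoothly on $W$.

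By Bernstein \cite[sec. 3]{Be} there are arbitrarily small compact open subgroups $H_f \sub G_f$ with two properties. First, the Hecke algebra $\cH$ of $(G_f,H_f)$ is finite over its center, which is a finitely generated algebra. Second, a smooth representation which is generated by a finite-dimensional $\cH$-module of $H_f$-fixed vectors has finite length. Both properties descend from $\overline{K} \cong \bbC$ to $K$. Take such an $H_f$ with $W^{H_f} \neq 0$.

The closed subspace $E \otimes W^{H_f}$ of $V$ is stable under $H_f \times G_\infty$, and $H_f$ acts on it through $\End(E)$. So $W^{H_f}$ is an admissible $G_\infty$-representation by \ref{factor}, and it is strongly admissible by \ref{nofinite}. By \ref{Schur}, applied to the center of $\cH$, it contains a non-zero finite-dimensional $\cH$-module. Hence $W$ contains an irreducible smooth $G_f$-representation $\pi$ with $\pi^{H_f}$ non-zero and finite-dimensional.

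{\it Step 4: conclusion.} Evaluation at a non-zero vector of $\pi^{H_f}$ identifies $Y = \Hom_{G_f}(\pi,W)$ with a closed subrepresentation of $W^{H_f}$. So $Y$ is strongly admissible for $G_\infty$. By \cite[2.2]{ST2}, $\pi$ embeds into a finite power of $C^\infty(H_f,K)$. Multiplying with matrix coefficients of $E$, as in \cite[3.3]{ST2}, shows that $E \otimes \pi$, with its finest locally convex topology, is strongly admissible.

For a compact open subgroup $H_\infty \sub G_\infty$ we thus have surjections $D(H_f)^a \to (E \otimes \pi)'$ and $D(H_\infty)^b \to Y'$. Their completed tensor product is a surjection
$$D(H_f \times H_\infty)^{ab} \longrightarrow (E \otimes_K \pi \otimes_K Y)' \;.$$
Hence $E \otimes \pi \otimes Y$ is strongly admissible. The algebra $\Delta = \End_{G_f}(\pi)$ is a finite-dimensional division algebra, so $E \otimes (Y \otimes_\Delta \pi)$ is a direct summand, and it is strongly admissible too. Evaluation maps it injectively and continuously into $V$. The image is closed, because both sides are admissible for $G_f \times G_\infty$. It is also non-zero and $G$-stable, so it is all of $V$.
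\end{proof}

\section{Twisted bimodules and two-sided ideals}

In this section \ref{hyp} is in force, and $\frmm$ and $\fra$ are as in \ref{a}. The integers $c$ and $n_0$ are those of Propositions \ref{PW} and \ref{diverge}.

\begin{thm}\label{control} Let $J \sub D$ be a closed two-sided ideal containing $\frmm$, and put $I = J \cap U$. Then
$$\fra J \sub DI \sub J \;.$$
\end{thm}

\begin{proof} For $m \ge 0$ let $\pr: D_m \to U_m$ be the projection onto the summand $h=1$ of (\ref{crossed}). Then $C_m = \pr(J_m)$ is a two-sided ideal of $U_m$ containing $\frmm$. The coefficient of $\delta_h$ in $x \in J_m$ is $\pr(x\delta_{h^{-1}})$, so $J_m \sub C_mD_m$.

{\it Step 1: we have $\fra C_m \sub J_m$.} Choose $n \ge m$ as in Theorem \ref{twists} below. Write $D_n = D' \oplus D''$, where $D'$ is the sum of the $U_n\delta_h$ with $h \in H_m$, and $D''$ is the sum of the others. Let $C'$ and $C''$ be the projections of $J_n$ to $D'$ and $D''$. There is an isomorphism of $U_n$-bimodules
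$$B := C'/(J_n \cap D') \cong C''/(J_n \cap D'') \;,$$
and $\frmm B=0$. The decompositions of $D'$ and $D''$ induce two finite filtrations of $B$. By Schreier's refinement theorem, $B$ has a finite filtration in which each graded piece $B_j$ is isomorphic to a subquotient of some $U_n\delta_h$ with $h \in H_m$, and to a subquotient of some $U_n\delta_{h'}$ with $h' \notin H_m$.

Tensoring on the right with $U_n\delta_{h^{-1}}$ does not change the left annihilator $Q_j$ of $B_j$. So \ref{twists}, with $g = h'h^{-1}$, shows that the closure of $Q_j$ in $U_m$ contains $\fra$. The left annihilator $Q$ of $B$ contains a product of the $Q_j$. As $\fra^2=\fra$, its closure in $U_m$ contains $\fra$ as well. By definition $QC' \sub J_n$.

The map $D_n \to D_m$ sends $D'$ into $U_m$ and $D''$ into the kernel of $\pr$, and it sends $J_n$ onto a dense subspace of $J_m$. Hence it sends $C'$ onto a dense subspace of $C_m$. Taking closures in $QC' \sub J_n$ gives $\fra C_m \sub J_m$.

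{\it Step 2: descent to $U$.} The ideals $U \cap J_m$ contain $\frmm$ and decrease with $m$, and their intersection is $I$. The bimodule $U/\frmm U$ has finite length \cite{BG}, so $U \cap J_m = I$ for all large $m$. Fix such an $m$. By \ref{PW} the closure of $C_{m+c}$ in $U_m$ is $U_mI'$, for a two-sided ideal $I' \sub U$. Step 1, at level $m+c$, gives $\fra I' \sub U \cap J_m = I$. Since $J_{m+c} \sub C_{m+c}D_{m+c}$, the image of $J$ in $D_m$ lies in $I'D_m$. So the image of $\fra J$ lies in $ID_m = D_mI$, and we pass to the limit over $m$.
\end{proof}

It remains to prove the following statement, which is the counterpart for bimodules of \cite[4.7]{OS}.

\begin{thm}\label{twists} For every $m \ge 0$ there is an $n \ge m$ with the following property. Let $g \in H \setminus H_m$, and let $B$ be a $U_n$-bimodule with $\frmm B=0$ which is isomorphic both to a subquotient of $U_n$ and to a subquotient of $U_n\delta_g$. Then the closure in $U_m$ of the left annihilator $Q$ of $B$ contains $\fra$.
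\end{thm}

\begin{proof} {\it Step 1: two diagonals.} Let $n$ be arbitrary for the moment. Both descriptions of $B$ induce on it the Banach topology of a finitely generated left module. Let $\frg \times \frg$ act on bimodules by $(\frx,\fry)b = \frx b - b\fry$. For $\frx \in \Lambda$ and $u \in U_n$ we have
$$(\frx,\frx)u = [\frx,u] \;, \qquad (\Ad(g)\frx,\frx)(u\delta_g) = [\Ad(g)\frx,u]\,\delta_g \;.$$
Both operators have norm at most $1$. Hence $(\frx,\frx)$ and $(\Ad(g)\frx,\frx)$ each have bounded powers on $B$.

For $\frz \in \Lambda$ the series $\exp(\ad \,\frz)$ converges to an automorphism of $U_n$. It preserves each $\Lambda_i$, and it preserves every two-sided ideal, because these are closed. Let $\Gamma$ be the group generated by these automorphisms. Each $\sigma \in \Gamma$ induces a topological automorphism of $B$ which conjugates $(\frx,\fry)$ into $(\sigma\frx,\sigma\fry)$. So every element of
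$$\Sigma_i(g) = \big\{(\frx,\frx), \; (\sigma \Ad(g)\frx,\sigma\frx) \;\big|\; \frx \in \Lambda_i, \; \sigma \in \Gamma\big\} \sub \Lambda_i \times \Lambda_i$$
has bounded powers on $B$. The set $\Sigma_i(g)$ depends neither on $n$ nor on $B$.

{\it Step 2: a uniform lattice.} As $g \neq 1$, there is an $i$ such that $\Ad(g)$ is not the identity on $\frg_i$. The $L$-span of $\Sigma_i(g)$ contains the diagonal of $\frg_i \times \frg_i$, and hence the elements $(\sigma(\Ad(g)\frx - \frx),0)$. Their first components span a non-zero $\Gamma$-stable subspace of $\frg_i$. Taking logarithms, we see that this subspace is an ideal, so it equals $\frg_i$. Thus $\Sigma_i(g)$ contains a basis $\xi_1, \ldots, \xi_e$ of $\frg_i \times \frg_i$. Let $\Xi$ be its $O_L$-span.

If $g'$ is close to $g$, the elements of $\Sigma_i(g')$ formed with the same $\frx$ and $\sigma$ are again a basis of $\Xi$. Since $H \setminus H_m$ is compact, there is an integer $a \ge 0$, depending only on $m$, such that for every $g \in H \setminus H_m$ we can choose $i$ and the $\xi_j$ with
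$$p^a(\Lambda_i \times \Lambda_i) \sub \Xi \sub \Lambda_i \times \Lambda_i \;.$$

{\it Step 3: boundedness of the left action.} We have $[p^a\Xi,p^a\Xi] \sub p^{2a}(\Lambda_i \times \Lambda_i) \sub p^a\Xi$. By the Poincar\'e--Birkhoff--Witt theorem, the $O_K$-algebra generated by $p^a\Xi$ is therefore spanned by the ordered monomials $(p^a\xi_1)^{k_1} \cdots (p^a\xi_e)^{k_e}$. These form a bounded family of operators on $B$, by Step 1. In particular, the $O_K$-subalgebra $\Theta \sub U$ generated by $p^{2a}\Lambda_i$ acts boundedly on $B$ from the left.

Let $b_1, \ldots, b_t$ generate $B$ as a right module. Then $u \mapsto (ub_1, \ldots, ub_t)$ is an injection $U_n/Q \to B^t$ of finitely generated left modules, hence a topological embedding. So $\Theta$ has bounded image in $U_n/Q$.

{\it Step 4: the choice of $n$.} Take $n' \ge m$ with $n' > 2a+n_0$, and put $n = n'+c$. By \ref{PW} the closure of $Q$ in $U_{n'}$ is $U_{n'}I$, for a two-sided ideal $I \supset \frmm$ of $U$. By Step 3 the image of $\Theta$ in $U_{n'}/U_{n'}I$ is bounded. By \ref{diverge} (ii) this is possible only if $\fra \sub I$. Thus $\fra$ lies in the closure of $Q$ in $U_{n'}$, and therefore in its closure in $U_m$.
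\end{proof}

\begin{cor}\label{level} If $J$ is as in \ref{control} and $J_{n_0} = D_{n_0}$, then $\fra \sub J$.
\end{cor}

\begin{proof} By \ref{control} we have $\fra \sub \fra J_{n_0} \sub D_{n_0}I$, and hence $\fra \sub U_{n_0}I$. Now \ref{diverge} (i) gives $\fra \sub I$.
\end{proof}

\begin{cor}\label{primes} The maps $I \mapsto DI$ and $J \mapsto J \cap U$ are inverse bijections between the prime ideals of $U$ and the closed prime ideals of $D$ which, in both cases, contain $\frmm$ but not $\fra$. If $\fra = U$, they are inverse bijections between all two-sided ideals of $U$ containing $\frmm$ and all closed two-sided ideals of $D$ containing $\frmm$.
\end{cor}

\begin{proof} We always have $DI \cap U = I$, by \ref{closed}. Together with \ref{control} this proves the second assertion.

Let $I \supset \frmm$ be prime with $\fra \not\sub I$. We claim that $DI$ is the only closed two-sided ideal $J$ with $J \cap U = I$. By Goldie's theorem some $x \in \fra$ is regular modulo $I$. As $D_n$ is flat over $U$, left multiplication by $x$ is injective on $(U/I) \otimes_U D_n = D_n/D_nI$ for all $n$, and hence on $D/DI$. By \ref{control} it kills $J/DI$, which proves the claim.

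Suppose now that $J_1J_2 \sub DI$ for two-sided ideals $J_1, J_2 \supset DI$, which we may take to be closed. Then $(J_1 \cap U)(J_2 \cap U) \sub I$. So $J_k \cap U = I$ for some $k$, and $J_k = DI$ by the claim. Thus $DI$ is prime. Conversely, if $J$ is a closed prime ideal, then $J \cap U$ is prime, because $(DI_1)(DI_2) = DI_1I_2$ for two-sided ideals $I_1, I_2$ of $U$. If $J$ contains $\frmm$ but not $\fra$, the claim gives $J = D(J \cap U)$.
\end{proof}

\section{Incoherence in the complex case}

\begin{para} Theorem \ref{main2} (ii) is local, so we work at the origin of $\bbC^r$, $r \ge 1$. We recall the description of $\cD^\infty$ by symbols, cf. \cite{SKK}, \cite{Bj}. Its sections over an open set $\Omega$ are the series $P = \sum a_\alpha \partial^\alpha$ whose symbol $\sum a_\alpha \xi^\alpha$ is holomorphic on $\Omega \times \bbC^r$ and is $O(e^{\vep|\xi|})$ for every $\vep>0$, uniformly on compact subsets of $\Omega$. They act on holomorphic functions, and $P$ multiplies $e^{\langle \,\cdot\, ,\xi\rangle}$ by its symbol at $\xi$. By Cauchy's estimates, for a germ $P$ at $0$ the linear form $\phi \mapsto (P\phi)(0)$ is continuous for the supremum norm on any polydisc around $0$.

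We denote the first coordinate by $x$ and put $\partial = \partial/\partial x$. Operators in the variable $x$ alone are also regarded as operators on $\bbC^r$. For $n \ge 1$ and $\xi \in \bbC$ put
$$z_n = 2^n \;, \qquad f(\xi) = \prod_{j \ge 1}\Big(1-\frac{\xi}{z_j}\Big) \;, \qquad g_n(\xi) = \prod_{j \neq n} \frac{1-\xi/z_j}{1-z_n/z_j} \;.$$
\end{para}

\begin{lemma}\label{interpol} Let $\Omega \sub \bbC$ be a disc.

(i) Let $a_n \in \cO(\Omega)$ be such that $\sum_n |a_n|$ converges locally uniformly. Then $P = \sum_n a_n(x)g_n(\pm\partial)$ belongs to $\cD^\infty(\Omega)$, and $P(e^{\pm z_nx}) = a_n(x)e^{\pm z_nx}$.

(ii) If $P \in \cD^\infty(\Omega)$ kills $e^{z_nx}$ for all $n$, then $P \in \cD^\infty(\Omega)f(\partial)$.
\end{lemma}

\begin{proof} (i) The function $F(t) = \prod_j(1+t/z_j)$, $t \ge 0$, is $O(e^{\vep t})$ for every $\vep>0$. We have $|f(\xi)| \le F(|\xi|)$. The product of the denominators in $g_n$ has absolute value at least $\gamma = \prod_{i \ge 1}(1-2^{-i})>0$, so $|g_n(\xi)| \le \gamma^{-1}F(|\xi|)$ for all $n$. Finally, $g_n(z_j)$ is $1$ for $j=n$ and $0$ otherwise.

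(ii) The symbol $P(x,\xi)$ vanishes at the zeros of $f$, which are simple. So $P(x,\xi)/f(\xi)$ is holomorphic. On each circle $|\xi| = \frac{3}{2}z_n$ we have $|f(\xi)| \ge \frac{1}{2}\prod_{i \ge 1}(1-\frac{3}{2}2^{-i})>0$. Any $\xi$ with $|\xi| \ge 1$ lies within such a circle of radius at most $3|\xi|$. By the maximum principle $P(x,\xi)/f(\xi)$ is the symbol of an operator $Q \in \cD^\infty(\Omega)$, and $P = Qf(\partial)$.
\end{proof}

\begin{para} We compare the element $(e^{z_nx})_n$ of $\prod_n \cO$ with its twist $(e^{-z_nx})_n$. After multiplication by small constants both lie in one cyclic module. (Hiding data behind small coefficients in an interpolation series is the device of Cornalba and Shiffman \cite{CS}.) Namely, by \ref{interpol} (i) the operators
$$P_+ = \sum_n e^{-z_n}g_n(\partial) \;, \qquad P_- = \sum_n e^{-z_n}e^{-2z_nx}g_n(\partial)$$
are defined for $|x|<\frac{1}{2}$, and $P_\pm(e^{z_nx}) = e^{-z_n}e^{\pm z_nx}$. The following statement implies Theorem \ref{main2} (ii).
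\end{para}

\begin{thm} The left module over the stalk $\cD^\infty_0$ formed by the triples $(A,B,C)$ with
\begin{equation}\label{relation}
AP_+ + BP_- + Cf(\partial) = 0
\end{equation}
is not finitely generated.
\end{thm}

\begin{proof} {\it Step 1: every relation decays.} Let $(A,B,C)$ satisfy (\ref{relation}) near the closed polydisc $\Delta_\rho$ of radius $\rho$. Applying (\ref{relation}) to $e^{z_nx}$ gives
$$\phi_n := A(e^{z_nx}) = -B(e^{-z_nx}) \;.$$
We use the first expression where ${\rm Re}(x) \le 0$ and the second where ${\rm Re}(x) \ge 0$. For every $\vep>0$ we obtain a constant $c_\vep$ such that
$$\log|\phi_n| \le c_\vep + \vep z_n - z_n|{\rm Re}(x)| \quad \mbox{on } \Delta_\rho \;.$$
For any $x_0 \in \bbC$, the mean value of $|{\rm Re}(x)|$ on the circle $|x-x_0| = \rho/2$ is at least $\rho/\pi$, as one sees by pairing opposite points. The function $\log|\phi_n|$ is subharmonic in $x$. With $\vep = \rho/\pi - \rho/4$ we conclude that
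$$\sup_{\Delta_{\rho/2}}|\phi_n| = O(e^{-\rho z_n/4}) \;.$$

{\it Step 2: finitely many generators give a uniform rate.} Suppose that finitely many relations $(A_i,B_i,C_i)$ generate all of them. They are defined near a common $\Delta_\rho$, with $\rho<1$. For any relation $(A,B,C)$ in the stalk we can write $A = \sum_i Q_iA_i$. By Step 1 and the continuity of $\phi \mapsto (Q_i\phi)(0)$,
\begin{equation}\label{rate}
A(e^{z_nx})(0) = O(e^{-\rho z_n/4}) \;.
\end{equation}

{\it Step 3: a relation with a slower rate.} Put $\delta = \rho/8$. By \ref{interpol} (i) the operators
$$A = \sum_n e^{-\delta z_n}e^{-z_nx}g_n(\partial) \;, \qquad B = -\sum_n e^{-\delta z_n}e^{z_nx}g_n(-\partial)$$
are defined for $|x|<\delta$, and $A(e^{z_nx}) = e^{-\delta z_n} = -B(e^{-z_nx})$. So $AP_+ + BP_-$ kills every $e^{z_nx}$. By \ref{interpol} (ii) there is a $C$ for which (\ref{relation}) holds. This relation violates (\ref{rate}).
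\end{proof}

\section{Norm estimates in enveloping algebras}\label{estimates}

We keep the notation of \ref{setup}, \ref{hyp} and \ref{a}. Fix a split Cartan subalgebra $\frt$ of $\frg_K = \frg \otimes_L K$ and simple roots $\alpha_1, \ldots, \alpha_\ell$. Let $W$ be the Weyl group and $\rho$ the half sum of the positive roots. Our reference for the structure of $U$ is \cite[ch. 7, 8]{Di}. The first proposition is related to Stanciu's control theorem \cite{Stn}. We allow a fixed loss of level, and in return we need no hypothesis on $p$ or on the shape of $\Lambda$.

\begin{prop}\label{PW} There is an integer $c \ge 0$ with the following property. Let $m \ge 0$, let $Q \sub U_{m+c}$ be a two-sided ideal containing $\frmm$, and let $\overline{Q}$ be its closure in $U_m$. Then $\overline{Q} = U_mI$, where $I = U \cap \overline{Q}$.
\end{prop}

\begin{proof} Let $F_NU$ be the filtration by degree. Let $\pr_\mu: U \to U$ be the projection onto the isotypic component of highest weight $\mu$ for the adjoint action. Extend that action to an algebra homomorphism $\ad: U \to \End_K(U_m)$. The operator $\ad(z)$ has norm at most $\|z\|_0$, for every $m$.

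{\it Step 1: the size of the projectors.} We claim that there is a $C \ge 1$ such that, whenever $N \ge 1$ and $\mu$ occurs in $F_NU$, some $z_{\mu,N} \in Z$ satisfies
$$\ad(z_{\mu,N}) = \pr_\mu \mbox{ on } F_NU \;, \qquad \|z_{\mu,N}\|_0 \le C^N \;.$$
Use the coordinates $\xi_i = \langle \xi,\alpha_i^\vee\rangle$ on $\frt^*$. Consider the points $w(\nu+\rho)$ with $w \in W$ and $\nu$ a highest weight occurring in $F_NU$. Their coordinates are integers which differ by at most $\kappa N$, for some integer $\kappa$ independent of $N$. The polynomial
$$q(\xi) = \prod_{i=1}^\ell \; \prod_{0<|j| \le \kappa N}\Big(1 - \frac{\xi_i - (\mu+\rho)_i}{j}\Big)$$
is $1$ at $\mu+\rho$ and vanishes at the other points; here $|j|$ is the usual absolute value. Its degree is $2\ell\kappa N$, and its coefficients have $p$-adic absolute value at most $|(\kappa N)!|^{-2\ell} \le p^{2\ell\kappa N}$. Identify $Z$ with $S(\frt)^W$ by the Harish-Chandra isomorphism, and put $z_{\mu,N} = \sum_w w(q)$. As $\mu+\rho$ is regular, this element acts on $F_NU$ as $\pr_\mu$.

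To bound its norm, choose generators $b_1=1, b_2, \ldots, b_e$ of the $Z$-module $S(\frt)$, and write $\xi_ib_j = \sum_k z_{ijk}b_k$. Let $C_1 \ge 1$ bound all $\|z_{ijk}\|_0$. By induction, a monomial of degree $k$ in the $\xi_i$ is a combination of the $b_j$ with coefficients in $Z$ of norm at most $C_1^k$. Summation over $W$ is $Z$-linear, and the claim follows.

{\it Step 2: expansion into isotypic components.} Choose $c$ with $p^c>C$. Write $u \in Q$ as $\sum_N u_N$, where $u_N$ collects the ordered monomials of degree $N$. Then
$$\|u_N\|_m \le p^{-cN}\|u\|_{m+c} \;, \qquad \|\pr_\mu(u_N)\|_m \le (C/p^c)^N\|u\|_{m+c} \;.$$
For each $N$ only finitely many $\pr_\mu(u_N)$ are non-zero. So the series $u^\mu = \sum_N \pr_\mu(u_N)$ converge in $U_m$, and $u = \sum_\mu u^\mu$. If $\mu$ occurs in $F_{N'}U$, then
$$\ad(z_{\mu,N'})u - u^\mu = \sum_{N>N'}\big(\ad(z_{\mu,N'}) - \pr_\mu\big)(u_N)$$
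has norm at most $(C/p^c)^{N'}\|u\|_{m+c}$ in $U_m$. Since $\ad(z_{\mu,N'})u \in Q$, letting $N'$ grow shows that $u^\mu \in \overline{Q}$.

By Kostant's theorem $\pr_\mu(U)$ is a finitely generated $Z$-module. Its image in the Banach space $U_m/\frmm U_m$ is therefore finite-dimensional, hence closed. So $u^\mu \in U + \frmm U_m$. As $\frmm U_m \sub \overline{Q}$, we get $u^\mu \in I + \frmm U_m \sub U_mI$. The ideal $U_mI$ is closed, so it contains $u$, and hence $\overline{Q}$. The other inclusion is clear.
\end{proof}

The next estimate takes the place of the integrality results of \cite[sec. 5]{OS}. Only simple roots enter, which is why no prime has to be excluded.

\begin{prop}\label{diverge} There is an integer $n_0 \ge 0$ such that the following holds for all $n \ge n_0$ and all two-sided ideals $I \sub U$ with $\frmm \sub I$ and $\fra \not\sub I$.

(i) $\fra \not\sub U_nI$.

(ii) For every $i$, and for $0 \le b < n-n_0$, the $O_K$-algebra generated by $p^b\Lambda_i$ has unbounded image in $U_n/U_nI$.
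\end{prop}

\begin{proof} Only finitely many weights $\lambda$ over $\overline{K}$ have an infinitesimal character which vanishes on $\frmm$. Let $\Lambda' \sub \frg_K$ be the $O_K$-span of a Chevalley basis $(y_\beta,h_\alpha,x_\beta)$. Choose $c_1 \ge 0$ such that $p^{c_1}\Lambda \sub \Lambda'$, $p^{c_1}\Lambda' \sub \Lambda \otimes O_K$, and $|p^{c_1}\lambda(h_\alpha)| \le 1$ for all these $\lambda$ and all simple roots $\alpha$. Put $n_0 = 2c_1$.

The ideal $I \otimes \overline{K}$ contains a product of prime ideals lying over it. As $\fra$ is idempotent, one of them does not contain $\fra$. This prime meets the center in a maximal ideal, so it is primitive \cite[8.5]{Di}. By Duflo's theorem \cite{Du} it is the annihilator of a simple highest weight module $L(\lambda)$, with $\lambda$ among the weights above. Let $v^+$ be a highest weight vector.

The module $L(\lambda)$ is a tensor product of simple highest weight modules for the $\frg_i$. None of these is finite-dimensional, for otherwise some $\fra_i$, and with it $\fra$, would kill $L(\lambda)$. Given $i$, there is hence a simple root $\alpha$ of $\frg_i \otimes K$ with $y_\alpha^jv^+ \neq 0$ for all $j$. For $u \in U$ write the component of $uv^+$ of weight $\lambda - j\alpha$ as $\varphi_j(u)y_\alpha^jv^+$. This defines linear maps $\varphi_j$ from $U$ to a finite extension of $K$, which vanish on $I$.

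The unit ball of $\|\cdot\|_n$ lies in the $O_K$-span of the ordered monomials in the Chevalley basis scaled by $p^{n-c_1}$, with the $y_\beta$ on the left and the $x_\beta$ on the right. Since $\alpha$ is simple, $\varphi_j$ kills such a monomial unless it is the product of $(p^{n-c_1}y_\alpha)^j$ with a monomial in the scaled basis of $\frt$. As $n-c_1 \ge c_1$, it follows that
$$|\varphi_j(u)| \le p^{-(n-c_1)j}\|u\|_n \;.$$
Thus $\varphi_j$ extends to $U_n/U_nI$, with the same bound.

Since $L(\lambda)$ is simple and not killed by $\fra$, it is spanned by $\fra v^+$. So $\varphi_0(\fra) \neq 0$, which proves (i). The element $p^{b+c_1}y_\alpha$ lies in $p^b\Lambda_i \otimes O_K$, and $\varphi_j$ takes the value $p^{(b+c_1)j}$ on its $j$-th power. That power therefore has norm at least $p^{(n-b-n_0)j}$ in $U_n/U_nI$, which proves (ii).
\end{proof}

\begin{lemma}\label{closed} For a left ideal $I \sub U$ one has $U \cap U_nI = I$ for all large $n$.
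\end{lemma}

\begin{proof} Let $S \sub {\rm gr}\,U$ be the symmetric algebra of $\Lambda \otimes O_K$. Choose $u_1, \ldots, u_t \in I$ whose principal symbols generate the ideal $S \cap {\rm gr}\,I$ of $S$. Let $n$ be so large that $\|p^{n\deg u_j}u_j\|_n \le 1$ for all $j$.

Let $u \in F_NU$, $v \in I$ and $\tau \in K^*$ satisfy $\|u-v\|_n \le |\tau|$. If $v$ has degree $N'>N$, its principal symbol lies in $\tau p^{nN'}(S \cap {\rm gr}\,I)$. It is then the symbol of an element $v' \in \sum_j Uu_j$ with $\|v'\|_n \le |\tau|$. Replacing $v$ by $v-v'$ lowers the degree and keeps the inequality. So if $u$ is in the closure of $I$, it is in the closure of the finite-dimensional space $I \cap F_NU$, and hence in $I$.
\end{proof}

\end{document}
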